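\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=0.9in]{geometry}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\f}{\mathfrak{f}}
\newcommand{\A}{\mathsf{A}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}

\title[The two-dimensional wave kinetic equation near equilibrium]{The Two-Dimensional Wave Kinetic Equation near Rayleigh--Jeans Equilibria: Stability and Superdiffusion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the wave kinetic equation of the cubic Schr\"odinger equation in two dimensions, without frequency cutoff or isotropy. Its nonsingular Rayleigh--Jeans equilibria are shown to be asymptotically stable under small, spatially localised perturbations, although the linearised collision operator has no spectral gap. The excess wave action spreads over a region of size $t^{3/4}(\log t)^{5/4}$, and its profile converges to the isotropic stable law of index $4/3$. The main step is the analysis of a Schur complement at small spatial frequencies, which is of order $|\xi|^{4/3}\log^{5/3}(1/|\xi|)$. We also prove stability for the spatially homogeneous equation under even, and in particular isotropic, perturbations.
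\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The wave kinetic equation of the cubic Schr\"odinger equation in the plane is the standard statistical model of optical turbulence \cite{DNPZ}. We show that small perturbations of its nonsingular Rayleigh--Jeans (RJ) equilibria give global solutions which return to equilibrium, and we find the law by which the excess wave action spreads in space. As far as we know, the stability of these equilibria on the whole frequency plane was open, even for spatially homogeneous and isotropic data.

In three dimensions the homogeneous isotropic problem was recently solved by Escobedo and Menegaki \cite{EM}, by means of a spectral gap. This mechanism depends on the dimension. By scaling, waves of wave number $R$ relax at a rate of order $R^{2d-6}$, up to logarithms, and for $d=2$ this rate degenerates as $R\to\infty$. A degeneracy of the same kind, located at low wave numbers, was treated by Menegaki and Xiang \cite{MX} for the kinetic FPUT equation. Their approach is our starting point.

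\subsection{The equation and the perturbation}
For $(t,x,k)\in\R_+\times\R^2\times\R^2$ we consider
\begin{equation}\label{eq:wke}
\partial_tf+k\cdot\nabla_xf=\mathcal C[f],\qquad
\mathcal C[f](k_0)=\int\big(f_1f_2f_3+f_0f_2f_3-f_0f_1f_3-f_0f_1f_2\big)\,dm_{k_0},
\end{equation}
where $f_i=f(t,x,k_i)$ and
\[
dm=dm_{k_0}\,dk_0=\delta(k_0+k_1-k_2-k_3)\,\delta(|k_0|^2+|k_1|^2-|k_2|^2-|k_3|^2)\,dk_0dk_1dk_2dk_3 .
\]
The second delta function equals $\delta(2(k_2-k_0)\cdot(k_3-k_0))$, so resonant quadruples are rectangles. In the orthonormal frame obtained by rotating the axes by $\vartheta\in[0,\pi)$,
\begin{equation}\label{eq:rect}
k_0=(a,b),\quad k_1=(a',b'),\quad k_2=(a',b),\quad k_3=(a,b'),\qquad dm=\tfrac12\,d\vartheta\,da\,db\,da'\,db'.
\end{equation}
The measure $dm$ is invariant under $k_0\leftrightarrow k_1$, under $k_2\leftrightarrow k_3$, and under exchange of the two pairs. We write
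\[
\Delta\phi=\sum_is_i\phi(k_i),\qquad (s_0,s_1,s_2,s_3)=(1,1,-1,-1).
\]
This expression vanishes on the space $\mathcal P=\{\alpha+\beta\cdot k+\gamma|k|^2\}$ of collision invariants.

The nonsingular RJ equilibria are $T/(\mu+|k-v|^2)$ with $T,\mu>0$ and $v\in\R^2$. Scaling and Galilean invariance reduce all of them to
\[
\f=1/w,\qquad w=\jb k^2=1+|k|^2 .
\]
Set $f=\f(1+g)$ and $\Pi=\f_0\f_1\f_2\f_3$. Since $\Delta w=0$, equation \eqref{eq:wke} becomes
\begin{equation}\label{eq:g}
\partial_tg+k\cdot\nabla_xg=Lg+\Gamma(g,g)+Q(g,g,g).
\end{equation}
The three terms on the right are $w_0\int\Pi\,n\,dm_{k_0}$, with $n$ equal respectively to
\[
-\Delta(wg),\qquad n_2=-\sum_{i<l}(s_iw_i+s_lw_l)g_ig_l,\qquad n_3=\sum_is_iw_i\prod_{l\ne i}g_l .
\]
We use the same letters for the associated symmetric multilinear forms.

Let $\mathcal H=L^2(\R^2_k)$, with norm $\|\cdot\|$ and bilinear pairing $(g,h)=\int gh\,dk$, and let $\mathscr R=L^2(\Pi\,dm)$. The map $Sg=\frac12\Delta(wg)$ is bounded from $\mathcal H$ to $\mathscr R$ by Lemma \ref{lem:point}. The symmetries of $dm$ give
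\begin{equation}\label{eq:S}
L=-S^*S,\qquad \Gamma=\tfrac12S^*n_2,\qquad Q=\tfrac12S^*n_3 .
\end{equation}
The Dirichlet form is
\[
D[\phi,\psi]=\frac14\int\Pi\,\Delta\phi\,\Delta\psi\,dm,\qquad D[\phi]=D[\phi,\bar\phi],\qquad \|Sg\|_{\mathscr R}^2=D[wg].
\]
After the Fourier transform $\hat g(\xi)=\int e^{-ix\cdot\xi}g\,dx$, the linear part of \eqref{eq:g} is
\[
B(\xi)=L-i\xi\cdot k .
\]
It generates a contraction semigroup on $\mathcal H$ and is symmetric for the pairing $(\cdot,\cdot)$.

\subsection{Main results}
We use the norms
\[
\|g\|_{-\sigma}=\|\jb k^{-\sigma}g\|,\qquad \|g\|_Y=\|g\|+\|\jb k^{-1/2}g\|_{L^\infty_k}.
\]
The first result identifies the slow mode of $B(\xi)$.

\begin{theorem}[Low-frequency mode]\label{thm:low}
There is a constant $\kappa>0$, and for all small $\xi\neq0$ there are $\lambda(\xi)>0$ and $u_\xi$ in the domain of $B(\xi)$, such that as $\xi\to0$
\[
\lambda(\xi)=(\kappa+o(1))\,|\xi|^{4/3}\log^{5/3}(1/|\xi|),
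\]
\[
\|u_\xi-\f\|\to0,\qquad \|Su_\xi\|_{\mathscr R}^2\le\pi\lambda(\xi),\qquad \|(B(\xi)+\lambda(\xi))u_\xi\|=o(\lambda(\xi)).
\]
\end{theorem}

The constant $\kappa$ is given in \eqref{eq:kappa}, in terms of a scale-invariant three-wave problem. The linear estimates allow for sources of the form \eqref{eq:S}.

\begin{theorem}[Linear estimates]\label{thm:lin}
Let $g$ be the mild solution of $\partial_tg=B(\xi)g+S^*F$, $g(0)=g_0\in\mathcal H$, where $F\in L^2(\R_+;\mathscr R)$. Then
\begin{align}
\sup_t\|g\|+\frac{|\xi|}{1+|\xi|}\Big(\int_0^\infty\|g\|_{-1}^2\,dt\Big)^{1/2}&\lesssim\|g_0\|+\|F\|_{L^2_t\mathscr R},\label{eq:lin1}\\
\sup_t\|g\|_Y&\lesssim\|g_0\|_Y+\sup_t\|g\|+\sup_t\|\jb k^{1/2}S^*F\|_{L^\infty_k}.\label{eq:lin2}
\end{align}
Moreover, with $\lambda=\lambda(\xi)$ and a factor $o(1)$ that depends only on $\xi\to0$,
\begin{equation}\label{eq:lin3}
\big|(g(t),\f)-e^{-t\lambda}(g_0,\f)\big|\le o(1)\sup_s\|g(s)\|+C\int_0^t\lambda^{1/2}e^{-\lambda(t-s)}\|F(s)\|_{\mathscr R}\,ds .
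\end{equation}
\end{theorem}

Our main theorem concerns the full equation. It requires no orthogonality or symmetry of the data.

\begin{theorem}[Nonlinear stability and superdiffusion]\label{thm:nl}
Let $g_0$ be real, and suppose that
\[
\mathcal E:=\big\|\,\|\hat g_0(\xi)\|_Y\big\|_{L^1_\xi\cap L^\infty_\xi}
\]
is sufficiently small. Then \eqref{eq:g} has a global mild solution with $g(0)=g_0$ and
\[
\Big\|\sup_{t\ge0}\|\hat g(t,\xi)\|_Y\Big\|_{L^1_\xi\cap L^\infty_\xi}+\Big(\int_0^\infty\|\jb k^{-1}g(t)\|^2_{L^\infty_xL^2_k}\,dt\Big)^{1/2}\lesssim\mathcal E .
\]
It is unique among mild solutions for which $\sup_x|g(t,x,\cdot)|$ is bounded in $Y$ on bounded time intervals, and $f=\f(1+g)$ stays nonnegative if it is so initially. Furthermore:
\begin{itemize}
\item[(i)] For every $\sigma>0$, as $t\to\infty$,
\[
\|\jb k^{-\sigma}g(t)\|_{L^\infty_xL^2_k}+\|\jb k^{-\sigma}g(t)\|_{L^2_{x,k}}\to0 .
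\]
\item[(ii)] Let $\rho=\int(f-\f)\,dk$, and assume that $\rho(0)\in L^1_x$, with integral $\mathcal M$. Put $r_t=t^{3/4}(\log t)^{5/4}$. Then, as $t\to\infty$, in the sense of tempered distributions,
\[
r_t^2\,\rho(t,r_tx)\longrightarrow\mathcal M\,\mathcal G(x),\qquad\hat{\mathcal G}(\xi)=\exp\big(-(3/4)^{5/3}\kappa\,|\xi|^{4/3}\big).
\]
\end{itemize}
\end{theorem}

The hypothesis holds, for example, when $g_0$ is small in $W^{3,1}(\R^2_x;Y)$. Part (ii) shows that the transport of wave action is not diffusive. The same tools give the planar counterpart of the stability theorem of \cite{EM}.

\begin{theorem}[Homogeneous stability]\label{thm:hom}
Let $f_0=\f(1+g_0)$, where $g_0=g_0(k)$ is real, even and sufficiently small in $Y$. Set
\[
\mu=\exp\Big(-\frac1\pi\int(f_0-\f)\,dk\Big),\qquad \f_\mu=\frac1{\mu+|k|^2}.
\]
Then $\partial_tf=\mathcal C[f]$ has a unique global solution with $f(0)=f_0$ and $h=f/\f_\mu-1\in C^1(\R_+;Y)$. It satisfies $\sup_t\|h(t)\|_Y\lesssim\|g_0\|_Y$, and $\|h(t)\|_{-\sigma}\to0$ for every $\sigma>0$.
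\end{theorem}

We do not obtain a rate in Theorem \ref{thm:nl}(i), and we do not treat homogeneous perturbations that fail to be even.

\subsection{Difficulties and strategy of the proof}
The collision frequency $\nu$ vanishes at infinity. Functions supported at large $|k|$, in a thin strip around the line $\xi\cdot k=\tau$, are therefore approximate eigenfunctions of $B(\xi)$ with eigenvalue $-i\tau$. So for $\xi\ne0$ the whole imaginary axis belongs to the spectrum. In the FPUT problem, transport clears a small disc around the origin of essential spectrum. Here it does not, and Rouch\'e's theorem and Riesz projections are unavailable.

In addition, $\f$ has infinite wave action, momentum fluctuations and energy. Among the functions in $\f\mathcal P$, only the multiples of $\f$ lie in $\mathcal H$. The others still cost no dissipation, and they have to be controlled on each dyadic scale.

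\smallskip\noindent
\textbf{(i) The low-frequency mode.} The following heuristic explains the exponents. At wave number $R$, collisions act at rate $R^{-2}\log R$, where the logarithm is the wave action carried by lower wave numbers. Transport acts at rate $|\xi|R$. The two balance when $R^3|\xi|=\log R$. A drift $\beta$ of the waves with $|k|<R$ carries a current of order $\beta\log R$, at a cost $|\beta|^2R^{-2}\log R$ in dissipation. Optimising in $\beta$ gives the rate
\[
|\xi|^2R^2\log R\sim|\xi|^{4/3}\log^{5/3}(1/|\xi|).
\]

For the proof we take the Schur complement of $z-B(\xi)$ on $\ker L$, at a positive value of $z$ of this size. The microscopic part is estimated in the norm given by the dissipation, and it converges after rescaling to the solution of a limiting problem. Two elementary facts make this possible. First, every rectangle decomposes into four rectangles with a prescribed common vertex, and this yields coercivity with the sharp logarithm. Second, multiplication by $z+i\xi\cdot k$ is injective on $\mathcal P$, so that transport controls the invariants scale by scale.

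\smallskip\noindent
\textbf{(ii) Linear estimates and nonlinear stability.} The second fact and Plancherel's theorem in time give \eqref{eq:lin1}. A splitting of the gain operator upgrades the $L^2_k$ bound to a weighted pointwise bound. In the nonlinear terms, the lower of two interacting frequencies is measured in the time-integrated norm. A contraction argument then closes.

\subsection{Relation to previous results}
We take from \cite{MX} the central idea: a Schur complement on the collision kernel, estimated in a norm weighted by the degenerate collision rate, can replace the spectral gap and reveals the fractional scale. The use of the slow mode as a test function and the passage from $L^2$ to weighted $L^\infty$ also follow that paper. The weighted approach goes back to Lukkarinen and Spohn \cite{LS}. It was used for nonlinear stability in \cite{GLM} and for a linear fractional limit in \cite{MM}.

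Fluid modes were introduced in \cite{EP}. For linear kinetic equations with heavy-tailed equilibria, fractional limits were found in \cite{MMM}, and the analysis of fluid modes by rescaling is due to \cite{BM,BKM}. Time-integrated estimates by Plancherel's theorem are in the spirit of \cite{Kato}. The $L^2$--$L^\infty$ scheme is that of \cite{Guo}, and norms that are $L^1$ in the spatial frequency were used for the Boltzmann equation in \cite{DLSS}. The rectangle geometry \eqref{eq:rect} is classical; see for instance \cite{FGH}.

For the Schr\"odinger wave kinetic equation, a derivation in dimensions $d\ge3$ is given in \cite{DH}, and the local theory is developed in \cite{GIT}. Homogeneous RJ states were shown to be stable under a frequency cutoff in \cite{Men}, and without cutoff, for isotropic data in three dimensions, in \cite{EM}. Stability of a Kolmogorov--Zakharov spectrum is the subject of \cite{Wang}. The global results \cite{Amp,AMPT} for the inhomogeneous equation concern small perturbations of the vacuum.

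\subsection{Notation and organisation of the article}
The symbols $\lesssim$ and $\sim$ denote inequalities up to constants that do not depend on $t$, $\xi$ or the dyadic indices. We write $\DD_j$ for the disc of radius $2^j$ centred at the origin, and
\[
\A_r[\phi]=\Big(r^{-2}\int_{|k|<r}|\phi|^2\,dk\Big)^{1/2}.
\]
The function $\eta\in C_c^\infty(\DD_0)$ is a fixed radial cutoff, with values in $[0,1]$ and equal to $1$ near $0$.

Sections \ref{sec:low}, \ref{sec:lin} and \ref{sec:nl} treat in turn the low-frequency mode, the linear estimates and the nonlinear theorems. The appendix contains the bounds on the collision integrals and is independent of the rest.

\section{The low-frequency mode of $B$}\label{sec:low}

\subsection{Coercivity modulo the collision invariants}
For $\phi\in L^2_{\rm loc}(\R^2)$ and $j\in\mathbb Z$, let $P_j=\alpha_j+\beta_j\cdot k+\gamma_j|k|^2$ be the $L^2(\DD_j)$-orthogonal projection of $\phi$ onto $\mathcal P$. Put
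\[
\delta_j=4^{-j}\A_{2^j}[\phi-P_j],\qquad p_j=4^{-j}|\alpha_j|+2^{-j}|\beta_j|+|\gamma_j|\sim4^{-j}\A_{2^j}[P_j].
\]
Comparing $P_j$ and $P_{j+1}$ on $\DD_j$ gives
\begin{equation}\label{eq:step}
4^{-j}|\alpha_{j+1}-\alpha_j|+2^{-j}|\beta_{j+1}-\beta_j|+|\gamma_{j+1}-\gamma_j|\lesssim\delta_j+\delta_{j+1}.
\end{equation}
If $k=(a,b)$ and $y=(a',b')$ in the frame $\vartheta$, we define
\[
E_y\phi(k,\vartheta)=\phi(k)+\phi(y)-\phi(a',b)-\phi(a,b').
\]
This is the value of $\Delta\phi$ on the rectangle with diagonal $[k,y]$ and orientation $\vartheta$.

\begin{lemma}\label{lem:coer}
We have $\sum_{j\ge1}j\,\delta_j^2\lesssim D[\phi]$.
\end{lemma}

\begin{proof}
Fix $y$. In the frame $\vartheta$, the difference $\phi-E_y\phi$ is a function of the first coordinate plus a function of the second. Hence, on every rectangle with orientation $\vartheta$,
\[
\Delta\phi=\sum_is_iE_y\phi(k_i,\vartheta).
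\]
We combine this with Lemma \ref{lem:local}, rescaled to $\DD_j$. For every $y$ we obtain
\begin{equation}\label{eq:anchor}
\delta_j^2\lesssim2^{-8j}\int_{\DD_j^4}|\Delta\phi|^2\,dm\lesssim2^{-6j}\int_0^\pi\!\!\int_{\DD_j}|E_y\phi|^2\,dk\,d\vartheta .
\end{equation}
Integrate against $\f(y)\,dy$ over $\DD_j$. Since $\int_{\DD_j}\f\gtrsim j$,
\[
j\,\delta_j^2\lesssim2^{-6j}\int_{k_0,k_1\in\DD_j}\f_1|\Delta\phi|^2\,dm .
\]
The lemma follows from
$\sum_{j\ge1}2^{-6j}\mathbf 1_{\{k_0,k_1\in\DD_j\}}\lesssim(w_0+w_1)^{-3}\le\f_0\f_2\f_3$.
\end{proof}

In particular $\ker L=\mathbb C\f$, because $\f\mathcal P\cap\mathcal H=\mathbb C\f$. The next lemma carries information from one large scale down to all smaller ones.

\begin{lemma}\label{lem:chain}
Let $J\ge1$ and $X_J=p_J+(D[\phi]/J)^{1/2}$. Then $|\beta_1|\lesssim2^JX_J$, and
\[
\A_{2^j}[\phi-\alpha_1-\beta_1\cdot k]\lesssim4^j(1+J-j)^{3/2}X_J,\qquad1\le j\le J.
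\]
If in addition $g=\f\phi\in\mathcal H$ and $(g,\f)=0$, then $|\alpha_1|\lesssim J^{5/2}X_J+2^{-J}\|g\|$.
\end{lemma}

\begin{proof}
Since $J/j\le1+J-j$, Lemma \ref{lem:coer} gives $\delta_j\lesssim(1+J-j)^{1/2}X_J$. Summing \eqref{eq:step} from $j$ to $J$ for $\gamma$, and from $1$ to $j$ for $\alpha$ and $\beta$, we find
\[
|\gamma_j|\lesssim(1+J-j)^{3/2}X_J,\qquad 4^{-j}|\alpha_j-\alpha_1|+2^{-j}|\beta_j-\beta_1|\lesssim(1+J-j)^{1/2}X_J .
\]
These bounds and $|\beta_J|\le2^JX_J$ give the first two claims. If $\int\phi w^{-2}=0$, then by parity
\[
\alpha_1\int_{\DD_J}w^{-2}=-\int_{\DD_J}(\phi-\alpha_1-\beta_1\cdot k)w^{-2}-\int_{\DD_J^c}g\f .
\]
Summing over dyadic shells bounds the first term by $CJ^{5/2}X_J$. The second is $O(2^{-J}\|g\|)$.
\end{proof}

\subsection{Control of the invariants by transport}
We first write the form $D$ at a large scale $R\ge2$. Put $\eps=1/R$ and $\ell=\log R$. For $q=(a,b)$ and $y=(a',b')$ in the frame $\vartheta$, define
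\[
H_{\eps,y}\Psi(q,\vartheta)=\frac{\mathbf 1_{\{|a'|<|a|,\ |b'|<|b|\}}\,E_y\Psi(q,\vartheta)}{\big[(\eps^2+|q|^2)(\eps^2+a'^2+b^2)(\eps^2+a^2+b'^2)\big]^{1/2}} .
\]
The indicator function selects the rectangles for which $y$ is the vertex closest to the origin. In that case $q$ is the farthest. By symmetry and scaling,
\begin{equation}\label{eq:scaled}
D[\Phi(\cdot/R),\Psi(\cdot/R)]=\frac{\ell}{R^{4}}\,\mathcal D_\eps(\Phi,\Psi),\qquad
\mathcal D_\eps(\Phi,\Psi)=\frac1{2\ell}\int(H_{\eps,y}\Phi,H_{\eps,y}\Psi)\,\frac{dy}{\eps^2+|y|^2},
\end{equation}
where the pairing is that of $L^2(dq\,d\vartheta)$.

Suppose that $\Psi\in C^2$ vanishes for $|q|>1/c$ and agrees with an element of $\mathcal P$ for $|q|<c$. The mixed second difference $E_y\Psi$ is bounded by $C\|\Psi\|_{C^2}\min(1,|a-a'|)\min(1,|b-b'|)$. On the support of the indicator, $|a-a'|\le2|a|$ and $|b-b'|\le2|b|$. Hence
\begin{equation}\label{eq:dom}
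|H_{\eps,y}\Psi|\lesssim\|\Psi\|_{C^2}\,\frac{\mathbf 1_{\{|q|\ge c\}}\mathbf 1_{\{|y|\le1/c\}}}{|q|\jb a\jb b}.
\end{equation}
The right side lies in $L^2(dq\,d\vartheta)$, so that
\begin{equation}\label{eq:upper}
D[\Psi(\cdot/R)]\lesssim_c\|\Psi\|_{C^2}^2\,R^{-4}\log R .
\end{equation}

\begin{lemma}\label{lem:transport}
Let $\xi\neq0$ and $z\in\mathbb C$, and suppose that $(z-B(\xi))g=h+S^*F$. Then $\phi=wg$ satisfies, for $j\ge1$,
\[
p_j\lesssim\delta_j+\frac{\sqrt j\,\big(D[\phi]^{1/2}+\|F\|_{\mathscr R}\big)+2^j\|h\|_{L^2(\DD_j\setminus\DD_{j-1})}}{4^j\,(|z|+2^j|\xi|)} .
\]
\end{lemma}

\begin{proof}
Let $\omega_j=|z|+2^j|\xi|$, and fix a nonzero $\eta_1\ge0$ in $C_c^\infty(\{1/2<|q|<1\})$. We pair the equation with $\f\psi$, where
\[
\psi=\omega_j^{-1}\,\eta_1(2^{-j}k)\,\overline{(z+i\xi\cdot k)P_j}.
\]
This gives
\[
\int(z+i\xi\cdot k)P_j\psi\,w^{-2}=-\int(z+i\xi\cdot k)(\phi-P_j)\psi\,w^{-2}-D[\phi,\psi]+(h+S^*F,\f\psi).
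\]
A product of nonzero polynomials cannot vanish on an open set. By compactness in the finite-dimensional spaces of normalised coefficients, the left side is therefore at least $c\,\omega_j4^jp_j^2$.

On the right, $|\psi|\lesssim4^jp_j$, so the first term is $O(\omega_j4^j\delta_jp_j)$ and $\|\f\psi\|\lesssim2^jp_j$. By \eqref{eq:upper}, $D[\psi]\lesssim jp_j^2$. Apply the Cauchy--Schwarz inequality to the last two terms and divide by $\omega_j4^jp_j$.
\end{proof}

\subsection{Reduction to a scalar Schur complement}
By rotation invariance we may fix the direction $e=\xi/|\xi|$. For small $\xi$, define $R\ge3$ and $Z$ by
\begin{equation}\label{eq:R}
R^3|\xi|=\ell=\log R,\qquad Z=\ell^3R^{-4}=\ell^{5/3}|\xi|^{4/3}.
\end{equation}
Then $\ell=(\frac13+o(1))\log(1/|\xi|)$.

Let $v=(Z-B(\xi))^{-1}\f$. The number $(v,\f)$ is real, since $B(\xi)$ commutes with $g\mapsto\overline{g(-k)}$. It is positive, since its real part is $Z\|v\|^2+D[wv]$. Recalling that $\|\f\|^2=\pi$, we define $\lambda$ and $u$ by
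\[
Z+\lambda=\frac{\pi}{(v,\f)},\qquad u=(Z+\lambda)v .
\]
Thus $Z+\lambda$ is the Schur complement of $Z-B(\xi)$ on $\ker L$. Write $u=\f-\chi$ and $\chi=\f\varphi$. Then
\begin{equation}\label{eq:u}
(Z-B(\xi))u=(Z+\lambda)\f,\qquad(\chi,\f)=0 .
\end{equation}
Pairing \eqref{eq:u} with $\bar u$ and taking real parts gives
\begin{equation}\label{eq:energy}
\pi\lambda=Z\|\chi\|^2+D[\varphi].
\end{equation}
Pairing it with $\f\psi$, for $\psi\in C_c^\infty$, gives
\begin{equation}\label{eq:weak}
D[\varphi,\psi]+\int(Z+i\xi\cdot k)\varphi\psi\,w^{-2}=\int(i\xi\cdot k-\lambda)\psi\,w^{-2}.
\end{equation}
We rescale by setting $\Phi_\eps(q)=\varphi(Rq)/\ell$. Then \eqref{eq:energy} reads
\begin{equation}\label{eq:energy2}
\pi\lambda/Z=\|\chi\|^2+\mathcal D_\eps(\Phi_\eps,\bar\Phi_\eps).
\end{equation}

\begin{lemma}\label{lem:apriori}
For small $\xi$ we have $\lambda\lesssim Z$. There are $\alpha_\eps=O(\eps)$ and $\beta_\eps=O(1)$ such that
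\begin{equation}\label{eq:bounds}
\A_r[\Phi_\eps-\alpha_\eps-\beta_\eps\cdot q]\lesssim r^{3/2}\quad(\eps\le r\le1),\qquad\int_{|q|>1}|\Phi_\eps|^2|q|^{-6}\,dq\lesssim1,
\end{equation}
and $\lambda/Z=-i\,e\cdot\beta_\eps+o(1)$.
\end{lemma}

\begin{proof}
Choose $J$ with $2^{J-1}<R\le2^J$. All dyadic quantities refer to $\varphi$. We apply Lemma \ref{lem:transport} to \eqref{eq:u}, noting that $wu=1-\varphi$ and $D[\varphi]\le\pi\lambda$. For $j\ge J$ this yields
\begin{equation}\label{eq:pj}
p_j\lesssim4^{-j}+\delta_j+\frac{\sqrt{j\lambda}+Z+\lambda}{\ell\,(2^j/R)^3}.
\end{equation}
In particular $X_J\lesssim R^{-2}+(\lambda/\ell)^{1/2}+(Z+\lambda)/\ell$.

Next we take $\psi=\eta_R:=\eta(\cdot/R)$ in \eqref{eq:weak}. Using parity and $(\chi,\f)=0$, we get
\begin{equation}\label{eq:lam}
\lambda\int\eta_Rw^{-2}=-i\int\xi\cdot k\,(\varphi-\alpha_1)\eta_R\,w^{-2}-D[\varphi,\eta_R]+Z\int\chi\f\,(1-\eta_R).
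\end{equation}
The integral on the left tends to $\pi$. By Lemma \ref{lem:chain}, the first term on the right is at most
\[
C|\xi|\sum_{j=1}^J2^{-j}\A_{2^j}[\varphi-\alpha_1]\lesssim|\xi|\,\ell R\,X_J=\ell^2R^{-2}X_J .
\]
By \eqref{eq:upper} and \eqref{eq:energy}, the other two terms are $O(\ell^{-1}\sqrt{Z\lambda})$ and $O(R^{-1}\sqrt{Z\lambda})$. Altogether
\[
\lambda\lesssim Z/\ell+\sqrt{Z\lambda}+\ell R^{-2}(Z+\lambda),
\]
and hence $\lambda\lesssim Z$. It follows that $\|\chi\|\lesssim1$ and $X_J\lesssim\ell R^{-2}$.

Set $\alpha_\eps=\alpha_1/\ell$ and $\beta_\eps=R\beta_1/\ell$. Lemma \ref{lem:chain} gives their bounds and the first estimate in \eqref{eq:bounds}. By \eqref{eq:pj} and Lemma \ref{lem:coer}, $\sum_{j\ge J}(p_j^2+\delta_j^2)\lesssim\ell^2R^{-4}$, which gives the second.

Finally, the first term on the right of \eqref{eq:lam} equals
\[
-\frac{iZ}{\ell}\int\frac{e\cdot q\,(\Phi_\eps-\alpha_\eps)\,\eta}{(\eps^2+|q|^2)^2}\,dq=-\frac{iZ}{\ell}\big(\pi\ell\,e\cdot\beta_\eps+O(1)\big),
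\]
by \eqref{eq:bounds}. The other two terms are $o(Z)$.
\end{proof}

\subsection{The limiting problem}
As $\eps\to0$, the measure in \eqref{eq:scaled} concentrates at $y=0$. This leads to the three-wave form
\[
\mathcal D_0(\Phi,\Psi)=\pi(H_0\Phi,H_0\Psi),\qquad H_0\Phi(q,\vartheta)=\frac{\Phi(a,b)-\Phi(a,0)-\Phi(0,b)}{|q|\,|a|\,|b|},
\]
and we write $\mathcal D_0(\Phi)=\mathcal D_0(\Phi,\bar\Phi)$. Let $\mathcal X$ be the space of $\Phi\in L^2_{\rm loc}(\R^2)$ such that
\[
\mathcal D_0(\Phi)<\infty,\qquad\int_{|q|>1}|\Phi|^2|q|^{-6}\,dq<\infty,\qquad\A_r[\Phi-\beta\cdot q]=o(r)\quad(r\to0)
\]
for some $\beta=\beta(\Phi)\in\mathbb C^2$. Let $\mathcal T$ consist of the functions in $C_c^\infty(\R^2)$ that have the form $\beta\cdot q+\gamma|q|^2$ near the origin. By \eqref{eq:dom}, $\mathcal T\subset\mathcal X$. We consider the equation
\begin{equation}\label{eq:limit}
\mathcal D_0(\Phi,\Psi)+i\int\frac{e\cdot q}{|q|^4}\,\Phi\Psi\,dq=i\pi\varsigma\,e\cdot\beta(\Psi)\qquad\text{for all }\Psi\in\mathcal T,
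\end{equation}
where $\varsigma\in\{0,1\}$. The integral converges absolutely for $\Phi\in\mathcal X$.

\begin{lemma}\label{lem:limit}
Every solution $\Phi\in\mathcal X$ of \eqref{eq:limit} satisfies $\mathcal D_0(\Phi)=\pi\varsigma\operatorname{Im}(e\cdot\beta(\Phi))$. For $\varsigma=1$ there is at most one solution in $\mathcal X$, and it has $\mathcal D_0(\Phi)>0$.
\end{lemma}

\begin{proof}
Write $\beta=\beta(\Phi)$ and $U=\Phi-\eta\,\beta\cdot q$.

\underline{Behaviour at the origin.} Apply \eqref{eq:anchor} with $y=0$ and the convention $\Phi(0)=0$. It gives $\sum_{j\in\mathbb Z}\delta_j^2\lesssim\mathcal D_0(\Phi)$. As $j\to-\infty$ we have $\alpha_j\to0$ and $\beta_j\to\beta$. Summing \eqref{eq:step} therefore gives
\[
\alpha_j=O(4^j),\qquad\beta_j-\beta=O(2^j),\qquad\gamma_j=o(|j|^{1/2}).
\]
Thus $\A_r[U]=o(r^2|\log r|^{1/2})$. Summing over dyadic shells, we deduce that
\begin{equation}\label{eq:On2}
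\int\min(1,e^n|q|)\,|U|^2|q|^{-6}\,dq=o(n^2)\qquad(n\to\infty),
\end{equation}
where $e^n$ denotes the exponential.

\underline{Truncation.} Take a real $\zeta\in C_c^\infty(-1,1)$ equal to $1$ on $[-\frac12,\frac12]$, and let $\zeta_n(q)=\zeta(n^{-1}\log|q|)$. The commutator $H_0(\zeta_nU)-\zeta_nH_0U$ is the sum of
\[
\frac{(\zeta_n(q)-\zeta_n(q'))\,U(q')}{|q|\,|a|\,|b|},\qquad q'=(a,0),
\]
and of the symmetric term with $(0,b)$. Substitute $b=|a|s$ and use $dq'=|a|\,da\,d\vartheta$. The squared $L^2$ norm of the displayed term becomes
\[
\int\frac{|U(q')|^2}{|q'|^6}\int_\R\frac{|\zeta_n(\sqrt{1+s^2}\,q')-\zeta_n(q')|^2}{s^2(1+s^2)}\,ds\,dq' .
\]
The difference in the numerator is $O(n^{-1}\log(1+s^2))$, and it vanishes unless $\sqrt{1+s^2}\,|q'|\ge e^{-n}$. So the inner integral is $O(n^{-2}\min(1,e^n|q'|))$. By \eqref{eq:On2} the commutator tends to zero in $L^2$. Consequently
\[
\Phi^{(n)}:=\eta\,\beta\cdot q+\zeta_nU\qquad\text{satisfies}\qquad\mathcal D_0(\Phi^{(n)}-\Phi)\to0 .
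\]

\underline{Energy identity.} Dilations and rotations commute with $H_0$, up to a scalar factor and a shift of $\vartheta$, and they act strongly continuously on $L^2(dq\,d\vartheta)$. Averaging $\zeta_nU$ over this group against a smooth approximate identity gives smooth functions, supported in a fixed annulus, that converge to $\zeta_nU$ in $L^2$ and for $\mathcal D_0$. Hence \eqref{eq:limit} holds for $\Psi=\overline{\Phi^{(n)}}$.

We have $\Phi^{(n)}=\zeta_n\Phi+(1-\zeta_n)\eta\,\beta\cdot q$. The first part contributes a purely imaginary number to the transport term. The second is supported in $|q|\le e^{-n/2}$ and contributes $O(e^{-n/2})$. Taking real parts and letting $n\to\infty$ proves the identity.

If $\mathcal D_0(\Phi)=0$, then test functions supported away from $0$ show that $(e\cdot q)\Phi=0$, so $\Phi=0$. Applied to the difference of two solutions, this proves uniqueness. It also proves positivity, since $\Phi=0$ does not solve \eqref{eq:limit} with $\varsigma=1$.
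\end{proof}

\subsection{Asymptotics as $\xi\to0$}

\begin{proof}[Proof of Theorem \ref{thm:low}]
Take any sequence $\xi\to0$. By Lemma \ref{lem:apriori}, along a subsequence, $\Phi_\eps\rightharpoonup\Phi$ in $L^2_{\rm loc}$ and $\beta_\eps\to\beta$. The bounds \eqref{eq:bounds} pass to the limit. We also record that
\begin{equation}\label{eq:small}
\A_r[\Phi_\eps]\lesssim r\qquad(\eps\le r\le1).
\end{equation}

\underline{The collision term.} Let $\varpi_\eps$ be the probability measure proportional to $\mathbf 1_{\{|y|<1/\ell\}}(\eps^2+|y|^2)^{-1}dy$. Its normalising constant is $(2\pi+o(1))\ell$. Put
\[
G_\eps=\int H_{\eps,y}\Phi_\eps\,\varpi_\eps(dy).
\]
By Jensen's inequality and \eqref{eq:energy2},
\begin{equation}\label{eq:jensen}
\pi\|G_\eps\|_{L^2}^2\le(1+o(1))\,\mathcal D_\eps(\Phi_\eps,\bar\Phi_\eps)\lesssim1 .
\end{equation}

We claim that $G_\eps\rightharpoonup H_0\Phi$. Test against a continuous function with compact support in $\{ab\ne0\}$. On this support, for small $\eps$, the indicator in $H_{\eps,y}$ equals $1$ and the denominator converges uniformly. Consider the four terms of $E_y\Phi_\eps$.
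\begin{itemize}
\item The term $\Phi_\eps(q)$ passes to the limit by weak convergence.
\item The term $\Phi_\eps(y)$ disappears, because \eqref{eq:small} gives $\int|\Phi_\eps|\,d\varpi_\eps\to0$.
\item For $\Phi_\eps(a',b)$, first integrate in $a$. The variables $(b-b',\vartheta)$ are polar coordinates centred at $y$ for the point $(a',b)$. We thus obtain the integral of $\Phi_\eps$ against functions that are supported in a fixed compact set and converge in $L^2$ as $(\eps,y)\to0$.
\item The term $\Phi_\eps(a,b')$ is treated in the same way.
\end{itemize}
This proves the claim. In particular $\Phi\in\mathcal X$ and $\beta(\Phi)=\beta$.

Now let $\Psi\in\mathcal T$. By \eqref{eq:dom} and the Cauchy--Schwarz inequality, the region $|y|\ge1/\ell$ contributes $O((\ell^{-1}\log\ell)^{1/2})$ to $\mathcal D_\eps(\Phi_\eps,\Psi)$. By dominated convergence, $H_{\eps,y}\Psi\to H_0\Psi$ in $L^2$ as $(\eps,y)\to0$. Hence
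\[
\mathcal D_\eps(\Phi_\eps,\Psi)=\pi(G_\eps,H_0\Psi)+o(1)\longrightarrow\mathcal D_0(\Phi,\Psi).
\]

\underline{The limit equation.} Take $\psi=\Psi(\cdot/R)$ in \eqref{eq:weak} and divide by $\ell^2R^{-4}$. Since $|\psi|\lesssim\min(1,|k|/R)$, the terms containing $Z$ and $\lambda$ are $O(Z\ell^{1/2}/R)$ before the division, and are negligible. We obtain
\[
\mathcal D_\eps(\Phi_\eps,\Psi)+i\int\frac{e\cdot q\,\Phi_\eps\Psi}{(\eps^2+|q|^2)^2}\,dq=\frac i\ell\int\frac{e\cdot q\,\Psi}{(\eps^2+|q|^2)^2}\,dq+o(1).
\]
The right side tends to $i\pi e\cdot\beta(\Psi)$. In the integral on the left, the region $|q|<r$ contributes $O(r+\eps)$ by \eqref{eq:small}, so we can pass to the limit. Thus $\Phi$ solves \eqref{eq:limit} with $\varsigma=1$. By Lemma \ref{lem:limit} it is independent of the subsequence.

\underline{Conclusion.} Since $\lambda$ is real, Lemmas \ref{lem:apriori} and \ref{lem:limit} give
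\[
\pi\lambda/Z\to\pi\operatorname{Im}(e\cdot\beta)=\mathcal D_0(\Phi)>0 .
\]
With \eqref{eq:R} this is the asserted asymptotic formula, where
\begin{equation}\label{eq:kappa}
\kappa=3^{-5/3}\pi^{-1}\mathcal D_0(\Phi).
\end{equation}
By \eqref{eq:jensen}, $\liminf\mathcal D_\eps(\Phi_\eps,\bar\Phi_\eps)\ge\mathcal D_0(\Phi)$, so \eqref{eq:energy2} forces $\|\chi\|\to0$. Finally, $\|Su\|_{\mathscr R}^2=D[\varphi]\le\pi\lambda$, and \eqref{eq:u} can be written as $(B(\xi)+\lambda)u=-(Z+\lambda)\chi$. So $u_\xi=u$ has all the stated properties.
\end{proof}

\section{Linear estimates}\label{sec:lin}

\begin{proof}[Proof of Theorem \ref{thm:lin}]
\underline{The energy and time-integrated estimates.} Transport is skew-adjoint, so
\[
\frac d{dt}\|g\|^2\le-\|Sg\|_{\mathscr R}^2+\|F\|_{\mathscr R}^2 .
\]
Hence
\begin{equation}\label{eq:diss}
\sup_t\|g\|^2+\|Sg\|^2_{L^2_t\mathscr R}\lesssim\|g_0\|^2+\|F\|^2_{L^2_t\mathscr R}.
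\end{equation}
Let $\xi\ne0$ and $z=z_1+i\tau$ with $z_1>0$. The Laplace transforms in time satisfy $(z-B(\xi))\tilde g=g_0+S^*\tilde F$. Decomposing into dyadic shells, and applying Lemmas \ref{lem:coer} and \ref{lem:transport} to $\phi=w\tilde g$, we get
\[
\|\tilde g\|_{-1}^2\lesssim\sum_{j\ge1}(p_j^2+\delta_j^2)\lesssim(1+|\xi|^{-2})\big(\|S\tilde g\|_{\mathscr R}^2+\|\tilde F\|_{\mathscr R}^2\big)+\frac{\|g_0\|^2}{(|\tau|+|\xi|)^2}.
\]
Integrate in $\tau$, use Plancherel's theorem and \eqref{eq:diss}, and let $z_1\to0$. This proves \eqref{eq:lin1}.

\underline{The pointwise estimate.} Write $L=-\nu+K$ as in Lemma \ref{lem:point}, and assume that the right side of \eqref{eq:lin2} is finite. Duhamel's formula reads
\[
g(t)=e^{-t(\nu+i\xi\cdot k)}g_0+\int_0^te^{-(t-s)(\nu+i\xi\cdot k)}\big(Kg+S^*F\big)(s)\,ds .
\]
Since $K$ is bounded on $Y$, iteration shows that $\|g\|_Y$ is bounded on bounded time intervals. Using $\nu\gtrsim\jb k^{-1}$ and \eqref{eq:K}, we find for $t\le T$ and $0<\theta<1$
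\[
\|\jb k^{-1/2}g(t)\|_{L^\infty}\le\|g_0\|_Y+C\sup_{s\le T}\Big(\theta\|\jb k^{-1/2}g\|_{L^\infty}+\theta^{-1/2}\|g\|+\|\jb k^{1/2}S^*F\|_{L^\infty}\Big).
\]
For small $\theta$ the first term in the bracket is absorbed. This proves \eqref{eq:lin2}, on any time interval $[0,T]$ and also for $\xi=0$.

\underline{The slow mode.} By the symmetry of $B(\xi)$,
\[
\frac d{dt}(g,u_\xi)+\lambda(g,u_\xi)=\big(g,(B(\xi)+\lambda)u_\xi\big)+(S^*F,u_\xi).
\]
By Theorem \ref{thm:low}, the right side is at most $o(\lambda)\|g\|+(\pi\lambda)^{1/2}\|F\|_{\mathscr R}$ in modulus. Integrating in time and using $\|u_\xi-\f\|\to0$ gives \eqref{eq:lin3}.
\end{proof}

\section{Nonlinear stability}\label{sec:nl}

\subsection{The inhomogeneous equation}

\begin{proof}[Proof of Theorem \ref{thm:nl}]
\underline{Existence.} For functions with $\hat g(\cdot,\xi)\in C(\R_+;\mathcal H)$ for almost every $\xi$, set
\[
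N_\infty(\xi)=\sup_t\|\hat g(t,\xi)\|_Y,\qquad N_2(\xi)=\Big(\int_0^\infty\|\hat g(t,\xi)\|_{-1}^2\,dt\Big)^{1/2},
\]
\[
\|g\|_{\mathcal Z}=\|N_\infty\|_{L^1\cap L^\infty}+\|N_2\|_{L^1}.
\]
Let $F=\frac12(n_2(g,g)+n_3(g,g,g))$, so that the nonlinearity in \eqref{eq:g} is $S^*F$. Products in $x$ become convolutions in $\xi$. By \eqref{eq:nlinf}, Lemma \ref{lem:nl} and Minkowski's inequality,
\[
\|\hat F(\cdot,\xi)\|_{L^2_t\mathscr R}+\sup_t\|\jb k^{1/2}S^*\hat F(t,\xi)\|_{L^\infty_k}\lesssim\big((N_\infty+N_\infty*N_\infty)*(N_\infty+N_2)\big)(\xi).
\]
The norm of the right side in $L^1_\xi\cap L^\infty_\xi$ is at most $C(\|g\|_{\mathcal Z}^2+\|g\|_{\mathcal Z}^3)$.

In two dimensions $|\xi|^{-1}$ is locally integrable, so multiplication by $1+|\xi|^{-1}$ maps $L^1\cap L^\infty$ into $L^1$. By \eqref{eq:lin1} and \eqref{eq:lin2}, the solution $g^\sharp$ of the linear equation with datum $g_0$ and source $S^*F$ satisfies
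\[
\|g^\sharp\|_{\mathcal Z}\le C\big(\mathcal E+\|g\|_{\mathcal Z}^2+\|g\|_{\mathcal Z}^3\big).
\]
Multilinearity gives the corresponding estimate for differences. For small $\mathcal E$, the map $g\mapsto g^\sharp$ is therefore a contraction on the real functions in the ball $\|g\|_{\mathcal Z}\le2C\mathcal E$. Its fixed point is the required solution. The stated bounds follow by Fourier inversion, which also shows that $\sup_x|g(t,x,\cdot)|$ is bounded in $Y$.

\underline{Uniqueness and positivity.} We use the norm $[\,\cdot\,]$ of Lemma \ref{lem:point}, for which $[\jb k^{-5/2}]<\infty$. Let $f,f'$ be two solutions with the same datum, and put $d(t,k)=\sup_x|f-f'|$. Integrating along characteristics and using Lemma \ref{lem:point}(i), we get $[d(t)]\le C_T\int_0^t[d(s)]\,ds$ for $t\le T$. Hence $d=0$.

By the same lemma, $\mathcal C[f]=\int f_1f_2f_3\,dm_k+\mathcal Vf$ with a bounded function $\mathcal V$. The negative part of $f_1f_2f_3$ is at most $f_1^-|f_2f_3|+f_2^-|f_1f_3|+f_3^-|f_1f_2|$. If $f(0)\ge0$, then $d=\sup_xf^-$ satisfies the same Gr\"onwall inequality and vanishes.

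\underline{Proof of (i).} For almost every $\xi$, the function $t\mapsto\|\hat g(t,\xi)\|_{-1}^2$ is integrable. It is also Lipschitz, because transport preserves this norm and the collision terms are bounded in $\mathcal H$. So it tends to zero. By interpolation with the bound in $\mathcal H$, $\|\hat g(t,\xi)\|_{-\sigma}\to0$ for every $\sigma>0$. Dominated convergence, with majorant $N_\infty\in L^1\cap L^2$, gives (i).

\underline{Proof of (ii).} By Lemma \ref{lem:nl}, for almost every $\xi$,
\[
\|\hat F(t,\xi)\|_{\mathscr R}\le\mathfrak h(t):=C\mathcal E\int\|\hat g(t,\xi')\|_{-1}\,d\xi',\qquad\mathfrak h\in L^2(\R_+).
\]
For any $T>0$, the integral in \eqref{eq:lin3} is thus at most
\[
\lambda^{1/2}\int_0^T\mathfrak h\,ds+\|\mathfrak h\|_{L^2(T,\infty)},
\]
uniformly in $t$. This tends to zero when $\xi\to0$ and then $T\to\infty$. Since $\hat\rho=(\hat g,\f)$ and $\hat\rho(0,\xi)\to\mathcal M$, we conclude that
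\[
\operatorname*{ess\,sup}_{|\xi|<r}\ \sup_{t\ge0}\big|\hat\rho(t,\xi)-\mathcal Me^{-t\lambda(\xi)}\big|\to0\qquad\text{as }r\to0 .
\]
The Fourier transform of $r_t^2\rho(t,r_tx)$ is $\hat\rho(t,\xi/r_t)$, which is uniformly bounded. By Theorem \ref{thm:low}, for each $\xi\neq0$,
\[
t\,\lambda(\xi/r_t)=(\kappa+o(1))\,|\xi|^{4/3}\Big(\frac{\log r_t}{\log t}\Big)^{5/3}\longrightarrow(3/4)^{5/3}\kappa\,|\xi|^{4/3}.
\]
Testing against Schwartz functions proves (ii).
\end{proof}

\subsection{The homogeneous equation}
Without transport, the invariants are controlled by interpolation instead.

\begin{lemma}\label{lem:nash}
If $g\in\mathcal H$ is even and $(g,\f)=0$, then $\|g\|_{-1}\|g\|_{-1/4}\lesssim\|g\|\,\|Sg\|_{\mathscr R}$.
\end{lemma}

\begin{proof}
We may assume $g\ne0$, so that $0<\|Sg\|_{\mathscr R}\lesssim\|g\|$. Choose $J\ge1$ with $2^J\sim\|g\|/\|Sg\|_{\mathscr R}$, and let $\phi=wg$. Then $p_J\lesssim2^{-J}\|g\|$, so $X_J\lesssim\|Sg\|_{\mathscr R}$. Since $\beta_1=0$, Lemma \ref{lem:chain} gives
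\[
\A_{2^j}[\phi]\lesssim4^jJ^{5/2}\|Sg\|_{\mathscr R},\qquad1\le j\le J.
\]
We sum over the shells of $\DD_J$ and use $\|g\|\sim2^J\|Sg\|_{\mathscr R}$ outside $\DD_J$. For $0<\sigma\le1$ this yields
\[
\|g\|_{-\sigma}\lesssim J^32^{(1-\sigma)J}\|Sg\|_{\mathscr R}.
\]
The product in the statement is therefore at most $CJ^62^{-J/4}\|g\|\,\|Sg\|_{\mathscr R}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hom}]
Since $\int(\f_\mu-\f)\,dk=-\pi\log\mu$, we have $\int(f_0-\f_\mu)\,dk=0$ and $|\mu-1|\lesssim\|g_0\|$. After rescaling we may thus assume that $\mu=1$ and $(g_0,\f)=0$.

By the appendix, the right side of \eqref{eq:g} is a continuous polynomial map on $Y$, so there is a unique maximal solution. It remains even and, by \eqref{eq:S}, orthogonal to $\f$. As long as $\|g\|_Y$ is small, Lemmas \ref{lem:nl} and \ref{lem:nash} give
\[
\frac d{dt}\|g\|^2\le-2\|Sg\|_{\mathscr R}^2+C\|g\|\,\|Sg\|_{\mathscr R}^2\le-\|Sg\|_{\mathscr R}^2 .
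\]
Then \eqref{eq:lin2} and \eqref{eq:nlinf} yield
\[
\sup_{t\le T}\|g\|_Y\lesssim\|g_0\|_Y+\sup_{t\le T}\|g\|_Y^2 .
\]
By continuity, the solution is global and $\sup_t\|g\|_Y\lesssim\|g_0\|_Y$.

Lemma \ref{lem:nash} also gives $\int_0^\infty\|g\|_{-1}^4\,dt\lesssim\|g_0\|^4$. The integrand is Lipschitz in time, so it tends to zero. Interpolation gives the convergence for every $\sigma>0$.
\end{proof}

\appendix
\section{Some properties of the collision operator}

\subsection{Coercivity on a disc}

\begin{lemma}\label{lem:local}
For $\phi\in L^2(\DD_0)$,
\[
\inf_{P\in\mathcal P}\|\phi-P\|_{L^2(\DD_0)}^2\lesssim\int_{\DD_0^4}|\Delta\phi|^2\,dm .
\]
\end{lemma}

\begin{proof}
The right side is the quadratic form of $4(\nu_0+K_0)$, where $\nu_0(k)=m_k(\DD_0^3)$ and $K_0$ is an integral operator. By \eqref{eq:rect}, the kernel of $K_0$ is $O(1+|k-k'|^{-1})$, so $K_0$ is compact. The function $\nu_0$ is bounded below. To see this, use the rectangles with $|a'|<|a|$, $|b'|<|b|$ when $|k|\ge1/2$, and those with $|a'|,|b'|<1/2$ when $|k|<1/2$. The form is therefore coercive on the orthogonal complement of its null space.

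If $\phi$ is in the null space, then so are its mollifications, on slightly smaller discs. Letting the rectangles shrink, we see that their Hessians vanish on orthogonal pairs of vectors. Each Hessian thus has the form $c(k)I$. Since $\partial_1c=\partial_2(\partial_1\partial_2\phi)=0$, and likewise $\partial_2c=0$, the function $c$ is constant. Hence the mollifications, and so $\phi$, belong to $\mathcal P$.
\end{proof}

\subsection{Pointwise bounds}
For fixed $k_0$ and $k_1$, as $\vartheta$ runs over $[0,\pi)$, each of $k_2$ and $k_3$ runs uniformly over the circle with diameter $[k_0,k_1]$. If this circle has centre $c$ and radius $r$, then
\begin{equation}\label{eq:circle}
\frac1\pi\int_0^\pi\f_2\,d\vartheta=\frac1{\jb{|c|+r}\jb{|c|-r}}\le\frac1{\max(\jb{k_0},\jb{k_1})}.
\end{equation}
We also use the identities
\begin{equation}\label{eq:line}
\f_2\f_3=\frac{\f_2+\f_3}{w_0+w_1},\qquad\int_\R\f_1\f_3\,db'=\frac{\pi}{\jb a\jb{a'}(\jb a+\jb{a'})},\qquad dk_2=|a-a'|\,da'\,d\vartheta .
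\end{equation}
Write $L=-\nu+K$, where
\[
\nu(k_0)=w_0\int\f_1\f_2\f_3\,dm_{k_0},\qquad Kg(k_0)=\int(2\f_1\f_3g_2-\f_2\f_3g_1)\,dm_{k_0}.
\]
Define the norm
\[
[U]=\|\jb k^{3/2}U\|_{L^\infty}+\sup_{|\omega|=1}\int|U(k)|\,\jb{k\cdot\omega}^{-1/4}\,dk .
\]
Note that $[\f]<\infty$ and $[\f g]\lesssim\|g\|_Y$.

\begin{lemma}\label{lem:point}
\begin{itemize}
\item[(i)] We have
\[
\int\big(|U_1V_2|+|U_1V_3|+|U_2V_3|\big)\,dm_{k_0}\lesssim[U][V]\jb{k_0}^{-1}.
\]
Each of the four trilinear terms in \eqref{eq:wke}, evaluated at $(U,V,W)$, converges absolutely and is $O([U][V][W]\jb{k_0}^{-5/2})$. In particular,
\begin{equation}\label{eq:nlinf}
\|\jb k^{1/2}\Gamma(g,h)\|_{L^\infty}\lesssim\|g\|_Y\|h\|_Y,\qquad\|\jb k^{1/2}Q(g,h,u)\|_{L^\infty}\lesssim\|g\|_Y\|h\|_Y\|u\|_Y .
\end{equation}
\item[(ii)] We have $\nu\sim\jb k^{-1}$ and $\|Sg\|_{\mathscr R}^2\le4\int\nu|g|^2\,dk$.
\item[(iii)] For $0<\theta<1$,
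\begin{equation}\label{eq:K}
\|\jb k^{1/2}Kg\|_{L^\infty}\lesssim\theta\,\|\jb k^{-1/2}g\|_{L^\infty}+\theta^{-1/2}\|g\| .
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
(i) Since $|V_2|\le[V]\jb{a'}^{-1/4}\jb b^{-5/4}$,
\[
\int|U_1V_2|\,dm_{k_0}\le[U][V]\int_0^\pi\jb b^{-5/4}\,d\vartheta\lesssim[U][V]\jb{k_0}^{-1}.
\]
The term $U_1V_3$ is symmetric to this one. Next,
\[
\int|U_2V_3|\,dm_{k_0}\lesssim[U][V]\int_0^\pi\jb a^{-1/2}\jb b^{-1/2}\,d\vartheta\lesssim[U][V]\jb{k_0}^{-1}.
\]
Three of the trilinear terms contain a factor evaluated at $k_0$, and their bound follows at once. In the remaining term we use $\max(w_2,w_3)\ge w_0/2$, and bound the corresponding factor pointwise. Finally, $\Gamma$ and $Q$ are $w$ times sums of such terms, with arguments of the form $\f$ or $\f g$. This gives \eqref{eq:nlinf}.

(ii) The upper bound on $\nu$ follows from $w_0\f_2\f_3\le\f_2+\f_3$ and (i). For the lower bound, restrict the integral to $|b|,|a'|,|b'|\le1$. There $w_1,w_2\le3$ and $w_3\le2w_0$, and the admissible angles have measure at least $c\jb{k_0}^{-1}$. The bound on $S$ follows from $|\Delta\phi|^2\le4\sum_i|\phi_i|^2$ and symmetry.

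(iii) By \eqref{eq:circle} and \eqref{eq:line}, the term in $g_1$ has a kernel bounded by $C\max(\jb{k_0},\jb{k_1})^{-3}$. It is therefore $O(\jb{k_0}^{-2}\|g\|)$. The term in $g_2$ is at most
\[
\pi\int_0^\pi\!\!\int_\R\frac{|g(a',b)|}{\jb a^2\jb{a'}}\,da'\,d\vartheta,\qquad\text{where}\quad\int_0^\pi\frac{d\vartheta}{\jb a^{2}}=\frac\pi{\jb{k_0}} .
\]
On the region $|a-a'|<\theta$ we have $\jb{k_2}\le2\jb{k_0}$, so this region contributes $O(\theta\jb{k_0}^{-1/2}\|\jb k^{-1/2}g\|_{L^\infty})$. On its complement, the Cauchy--Schwarz inequality and the last identity in \eqref{eq:line} give $O(\theta^{-1/2}\jb{k_0}^{-1/2}\|g\|)$.
\end{proof}

\subsection{The nonlinear terms in the dissipation norm}

\begin{lemma}\label{lem:nl}
With sums over all permutations of the arguments,
\[
\|n_2(g,h)\|_{\mathscr R}\lesssim\sum\|g\|_{-1}\|h\|_{-1/4},\qquad\|n_3(g,h,u)\|_{\mathscr R}\lesssim\sum\|g\|_{-1}\|h\|_{-1/4}\|u\|_Y .
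\]
\end{lemma}

\begin{proof}
We bound the squared norm of each term by $\iint\mathcal W(k,k')|g(k)|^2|h(k')|^2\,dk\,dk'$, with an additional factor $\|u\|_Y^2$ in the cubic case. Let $\underline r$ and $\overline r$ be the smaller and the larger of $\jb k$ and $\jb{k'}$. It suffices to prove that $\mathcal W\lesssim\underline r^{-2}\,\overline r^{\,-1/2}$. By symmetry there are three cases.

For $(w_0+w_1)g_0h_1$, formulas \eqref{eq:line} and \eqref{eq:circle} give
\[
\mathcal W=\tfrac12(\f_0+\f_1)\int_0^\pi(\f_2+\f_3)\,d\vartheta\lesssim\underline r^{-2}\,\overline r^{\,-1}.
\]

For $(w_0-w_2)g_0h_2$, the factor $w_0-w_2=a^2-a'^2$ cancels the singular Jacobian:
\[
\mathcal W=\frac{\pi\,\f_0\f_2\,(a^2-a'^2)^2}{2|a-a'|\jb a\jb{a'}(\jb a+\jb{a'})}\lesssim\f_0\f_2\max(\jb a,\jb{a'})\le\underline r^{-2}\,\overline r^{\,-1}.
\]

For $w_3g_0h_1u_2$, we use $|u_2|^2\le\|u\|_Y^2\,w_2^{1/2}$ and $w_3\le w_0+w_1$. By the Cauchy--Schwarz inequality and \eqref{eq:circle},
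\[
\mathcal W\le\tfrac12(\f_0+\f_1)\int_0^\pi\f_2^{1/2}\,d\vartheta\lesssim\underline r^{-2}\,\overline r^{\,-1/2}.\qedhere
\]
\end{proof}

\end{document}
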